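\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcrl}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\lt}{in}

\begin{document}
\title{A characterization of the finitely presented\\ abelian-by-polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
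\maketitle

\begin{abstract}
We give a necessary and sufficient condition for an extension of an abelian group by a polycyclic group to be finitely presented. The condition involves only the module, and it extends the theorem of Bieri and Strebel on metabelian groups. For modules over Heisenberg groups it shows that Strebel's sufficient condition is also necessary.
\end{abstract}

\section{Introduction}

\textbf{1.} Let $G$ be a finitely generated group with an abelian normal subgroup $A$, and let $Q=G/A$ be polycyclic. When is $G$ finitely presented? For abelian $Q$, Bieri and Strebel \cite{BS} found the answer in 1980: for each non-zero homomorphism $\chi\colon Q\to\R$, the module $A$ must be finitely generated over one of the monoids $\{\chi\ge0\}$ and $\{\chi\le0\}$.

Robinson and Strebel \cite{RS} then constructed finitely presented examples in which $Q$ is a Heisenberg group. Work of Brookes, Roseblade and Wilson \cite{BRW}, completed by Brookes \cite{Bro}, limits how far such examples can go:
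\begin{equation}\label{eq:Brookes}
\parbox{.85\textwidth}{\emph{A finitely presented abelian-by-polycyclic group has a subgroup of finite index that is an extension of a nilpotent group by a nilpotent group of class at most two.}}
\end{equation}
The possible Fitting quotients were studied further in \cite{BG} and \cite{GS}. These results restrict the group that acts, but they do not say which modules occur.

\smallskip
\textbf{2.} The condition of Bieri and Strebel remains necessary for polycyclic $Q$; see \cite[Thm.\ C]{BNS} and \cite[Cor.\ 5.8]{Str}. In the other direction, Strebel \cite{Str} proved that $Q\ltimes A$ is finitely presented if $Q$ is nilpotent and a condition of the same kind holds at every level of a central series. For $Q$ of class two and the lower central series, this adds a requirement on the action of $Q'$. He asked to what extent finite presentability forces that requirement \cite[Rem.\ 5.9]{Str}. The difficulty is that a non-zero character of $Q'$ does not extend to $Q$, so it does not cut $G$ into two halves in any evident way.

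\smallskip
\textbf{3.} The following notion closes the gap between the necessary and the sufficient conditions.

\begin{dfn}
Let $Q$ be polycyclic and let $A$ be a $\Z Q$-module with finite generating set $\A$. We call $A$ \emph{Heisenberg-tame} if the following holds for every $K\lhd Q$ such that $Q/K$ is nilpotent of class at most two with infinite cyclic centre $H/K=\langle tK\rangle$:
\[
\A\cdot\Z H\ \text{ is finitely generated over }\ \Z K[t]\ \text{ or over }\ \Z K[t^{-1}].
\]
\end{dfn}

The case $Q/K\cong\Z$ is included. The choice of $\A$ does not matter.

\begin{mthm}\label{thm:A}
Let $G$ be finitely generated, with $A\lhd G$ abelian and $Q=G/A$ polycyclic. Then $G$ is finitely presented if and only if $Q$ has a subgroup $P$ of finite index such that $\gamma_3P$ acts nilpotently on $A$ and $A$ is Heisenberg-tame over $P$.
\end{mthm}

\begin{mthm}\label{thm:B}
Suppose in addition that $\gamma_3Q$ acts nilpotently on $A$, as it does if $Q$ is nilpotent of class two. Then the following are equivalent:
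\begin{enumerate}[(i)]
\item $G$ is finitely presented;
\item $G$ is of type $\FP_2$;
\item there is a finite set $\A\subseteq A$ such that, for every partition $Q=S\sqcup S'$, the additive group of $A$ is generated by $\A S$ or by $\A S'$;
\item $A$ is Heisenberg-tame.
\end{enumerate}
\end{mthm}

\begin{mcrl}\label{crl:C}
The finite presentability of an extension of an abelian group $A$ by a polycyclic group $Q$ depends only on the $\Z Q$-module $A$.
\end{mcrl}

\begin{mcrl}\label{crl:D}
If $Q$ is a Heisenberg group, of any rank, then $G$ is finitely presented if and only if $A$ is tame in the sense of \cite{Str} with respect to the series $1<Q'<Q$.
\end{mcrl}

There is no restriction on the additive structure of $A$, and the extension need not split.

\smallskip
\textbf{4.} Section \ref{sec:tame} collects preliminaries. The main new ingredient is Theorem \ref{thm:escape}. It says that a central character which fails the finiteness condition is still detected by a large piece of a half-space in exponential coordinates, although that half-space is not a monoid. Section \ref{sec:fan} proves this by counting, Section \ref{sec:nec} derives the necessity of tameness, and Section \ref{sec:suff} proves sufficiency. Section \ref{sec:end} assembles the results and gives an example.

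Several ideas are borrowed. The fan of Section \ref{sec:fan} is a version of the invariant of Brookes and Groves, whose polyhedrality over division rings is due to Wadsley; see \cite{BG,Wad}. Lemma \ref{lem:lead} is the usual argument for the finiteness of a Gr\"obner fan. Lemma \ref{lem:iso} is a form of Bernstein's inequality (compare \cite{Bro}), and \eqref{eq:bal} is the balancing condition of tropical geometry \cite{MS}. The comparison of local upper bounds with a global dimension is modelled on local holomorphic Morse inequalities \cite{Ber}. The tree in Section \ref{sec:nec} and the shortening of commutators in Section \ref{sec:suff} go back to \cite{BS}.

\section{Heisenberg-tame modules}\label{sec:tame}

Throughout, $Q$ is polycyclic and $A$ is a right $\Z Q$-module with finite generating set $\A$. For $X\subseteq A$ and $S\subseteq Q$ we now write $XS$ for the \emph{additive subgroup} generated by the products. By Hall \cite{Hal}, group rings of polycyclic groups are noetherian, and finitely generated abelian-by-polycyclic groups satisfy the maximal condition on normal subgroups.

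\subsection{Invariant characters}

A \emph{character} of $H\le Q$ is a homomorphism $\chi\colon H\to\R$. It is \emph{discrete} if its image is infinite cyclic. Put $H_\chi=\{h:\chi(h)\ge0\}$. Let $\Delta(H)$ consist of $0$ and the characters $\chi$ for which $\A H$ is not finitely generated over $\Z H_\chi$. It is the cone over the complement of $\Sigma^0(H;\A H)$. By \cite[Prop.\ 2.8, Cor.\ 2.10]{Str} it is closed, and for $\chi\ne0$,
\begin{equation}\label{eq:crit}
\chi\notin\Delta(H)\iff\A\subseteq\A\{\chi>0\}\iff\A H=\A\{\chi>r\}\text{ for all }r.
\end{equation}
We call $A$ \emph{weakly tame} if $\Delta(Q)\cap-\Delta(Q)=\{0\}$.

A character $\chi$ of $H$ is \emph{invariant} if $H\ge Q'$ and $\chi([H,Q])=0$. It is \emph{maximal} if, in addition, $\chi\neq0$ and $H=\{h\in Q:\chi([h,Q])=0\}$. Thus $A$ is Heisenberg-tame precisely when no discrete maximal character satisfies $\pm\chi\in\Delta(H)$.

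Finite generation over $\Z H_\chi$ passes to finite sums and to $\Z H$-subquotients \cite[Cor.\ 2.14]{Str}. If $\chi$ is invariant, it also passes from $\A H$ to $(\A H)q$. So for invariant $\chi$, membership in $\Delta(H)$ does not depend on $\A$.

\subsection{Leading terms}

The total orders of a free abelian group form a compact space. Two orders are close if they give the same signs to a large finite set.

\begin{lem}\label{lem:lead}
Let $L\lhd Q$ with $Q/L$ free abelian. Then $N(\prec)=\A L\cap\A\{q:qL\prec0\}$ is a locally constant function of the total order $\prec$ of $Q/L$.
\end{lem}

\begin{proof}
Lift a basis of $Q/L$ to $q_1,\dots,q_e$. Let $R\subseteq\Z Q[s]$ be the ring generated by $\Z L$ and $s,q_1s,\dots,q_es$. It is an iterated skew polynomial ring, hence noetherian. It is graded by the pairs $(x,n)$ with $x\in\mathbb N^e$ and $\sum x_i\le n$. Let $I$ be the kernel of the natural map $R^{\A}\to A[s]$, and $I_n$ its part of degree $n$ in $s$. The leading term of $f\in I_n$ is its non-zero component with the largest $x$.

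The leading terms span a submodule $\lt_\prec I$, generated by the leading terms of finitely many $f_i$. Let $\prec'$ order the exponents of each $f_i$ as $\prec$ does. Then $\lt_\prec I\subseteq\lt_{\prec'}I$. Given $f\in I_n$, run through the exponents in decreasing $\prec'$-order. Whenever the current component lies in $\lt_\prec I$, remove it by subtracting an element of $I_n$ with that $\prec'$-leading term. The result lies in $I_n$ and has no non-zero component in $\lt_\prec I$, so it is $0$. In particular the $\prec'$-leading term of $f$ was removed. Hence $\lt_\prec I=\lt_{\prec'}I$.

Finally, $b\in(\Z L)^{\A}$ maps into $N(\prec)$ if and only if $bq_1^{x_1}\cdots q_e^{x_e}s^n\in\lt_\prec I$ for some $(x,n)$.
\end{proof}

\begin{crl}\label{crl:rational}
Let $H\le Q$ and $0\neq\chi\in\Delta(H)$. Let $T$ be the space of characters of $H$ that vanish on $\ker\chi$. Then $\Delta(H)$ contains a neighbourhood of $\chi$ in $T$.
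\end{crl}

\begin{proof}
Apply the lemma to $H$, the module $\A H$ and $L=\ker\chi$. By \eqref{eq:crit}, the characters near $\chi$ with kernel exactly $L$ lie in $\Delta(H)$. They are dense near $\chi$ in $T$, and $\Delta(H)$ is closed.
\end{proof}

Discrete characters are dense in $T$. So weak tameness need only be tested on discrete characters of $Q$, and Heisenberg-tame modules are weakly tame.

\section{The fan of a discrete character}\label{sec:fan}

In Sections \ref{ss:rank}--\ref{ss:cons} we fix an invariant character $\chi\in\Delta(H)$ with image $\Z$, such that $V=Q/H$ is free abelian. Let $v\colon Q\to V$ be the projection, let $K=\ker\chi$, and choose $t\in H$ with $\chi(t)=1$. We assume that the alternating form $\omega(v(p),v(q))=\chi([p,q])$ is non-zero; it may be degenerate. Exponential coordinates on $Q/K$ give a function $z\colon Q\to\R$ that extends $\chi$ and satisfies
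\begin{equation}\label{eq:z}
z(pq)=z(p)+z(q)+\tfrac12\omega(v(p),v(q)).
\end{equation}
Identify $V_\R=V\otimes\R$ with its dual by an inner product. Let $\B$ be the closed unit ball, and define a skew operator $J$ by $\ip{Jx}u=\frac12\omega(u,x)$.

\subsection{A rank function}\label{ss:rank}

The ring $\Z H_\chi=\Z K[t]$ is noetherian. By \eqref{eq:crit}, the finitely generated $\Z K$-module $\A H_\chi/\A H_\chi t$ is non-zero. Let $\alpha$ be its Krull dimension. For a finitely generated $\Z K$-module of Krull dimension at most $\alpha$, let $\lambda$ be the number of $\alpha$-critical factors in a critical composition series \cite[\S6.2]{MR}. This length is additive, and it is unchanged when a module is twisted by an automorphism of $K$.

Let $Y$ be a finitely generated $\Z H$-subquotient of $A$. A \emph{lattice} in $Y$ is a finitely generated $\Z H_\chi$-submodule $\Lambda$ with $\Lambda H=Y$. Lattices have two basic properties.
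\begin{itemize}
\item Any two are joined by a chain with steps $\Lambda t\subseteq\Lambda'\subseteq\Lambda$. For such a step, $\Lambda/\Lambda t$ and $\Lambda'/\Lambda't$ have filtrations whose factors agree up to twisting.
\item For $Y'\le Y$, the sequence of lattices $\Lambda\cap Y'\to\Lambda\to\Lambda/(\Lambda\cap Y')$ stays exact modulo $t$.
\end{itemize}
Since $Y$ is a subquotient of a finite sum of modules $(\A H)q$, it follows that $\Lambda/\Lambda t$ has Krull dimension at most $\alpha$, and that
\[
\rho(Y)=\lambda(\Lambda/\Lambda t)
\]
is well defined, additive and invariant under $Q$. Extend $\rho$ to all $\Z H$-subquotients of $A$ by taking suprema. For $T,T'\subseteq V$ put
\[
M(T)=\A\,v^{-1}(T),\quad\rho(T)=\rho(M(T)),\quad\rho(T\mid T')=\rho\bigl(M(T\cup T')/M(T')\bigr).
\]
These numbers are invariant under translation, and $\rho(\{0\})>0$.

\subsection{The fan}

Write $M_0=M(\{0\})$ and define
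\[
C=\{\psi\in V_\R:\rho(\{0\}\mid\{\psi<0\})>0\}.
\]

\begin{lem}\label{lem:D}
There is a finite set $D\subseteq V$ such that, for all $\psi\in V_\R$,
\[
M_0\cap M(\{\psi<0\})=M_0\cap M(\{u\in D:\psi(u)<0\}).
\]
\end{lem}

\begin{proof}
Consider all total orders $\pi$ of all torsion-free quotients $V/\ell$. Viewed as sign functions on $V$, they form a compact space. Put $X(\pi)=M_0\cap M(\{\pi<0\})$. Given $\pi$, take a finite set containing generators of $\ell$, the finite set provided by Lemma \ref{lem:lead}, and a finite set $D_0\subseteq\{\pi<0\}$ with $X(\pi)\subseteq M(D_0)$. Let $\pi'$ agree with $\pi$ on this set. Breaking the ties of $\pi'$ by $\pi$ gives an order $\pi''$ of $V/\ell$ close to $\pi$. Therefore
\[
X(\pi')\subseteq X(\pi'')=X(\pi)=M_0\cap M(D_0)\subseteq X(\pi').
\]
Compactness finishes the proof.
\end{proof}

So $C$ is closed, contains $0$, and is a union of relatively open cells of the arrangement of hyperplanes $u^\perp$, $u\in D$. Let $d=\dim C$. We call the $d$-dimensional cells of $C$ \emph{facets} and the $(d-1)$-dimensional ones \emph{walls}.

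For a facet $\sigma$, let $U_\sigma$ be its span, $\pi_\sigma$ the orthogonal projection onto $U_\sigma$, and $\ell_\sigma=V\cap U_\sigma^\perp$. An order of $V/\ell_\sigma$ is \emph{compatible} with $\sigma$ if it has the same signs on $D$ as the points of $\sigma$. By Lemma \ref{lem:lead} we may enlarge $D$ so that all compatible orders $\prec$ give the same module $M(\ell_\sigma)\cap M(\{u\prec0\})$. Put
\[
m_\sigma=\rho(\ell_\sigma\mid\{u\prec0\})\ge1 .
\]

There is $c>0$ with the following property: for each $\psi\notin C$ there is $T'\subseteq D$ with
\begin{equation}\label{eq:gain}
\rho(\{0\}\mid T')=0\quad\text{and}\quad\psi(u)\le-c\dist(\psi,C)\ \text{ for all }u\in T'.
\end{equation}
Indeed, maximize $\min_{u\in T'}(-\psi(u))$ over the sets $T'\subseteq D$ with $\rho(\{0\}\mid T')=0$. The result is a homogeneous piecewise linear function of $\psi$, positive outside $C$, and so it dominates a positive multiple of $\dist(\psi,C)$ there.

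Apply \eqref{eq:gain} to a point $\psi=x$ of $V$. If $\dist(x,C)$ exceeds a fixed constant, then $|x+u|<|x|$ for $u\in T'$. So $x$ adds no rank to the points of smaller norm. Hence
\begin{equation}\label{eq:crude}
\rho(V\cap\text{a ball of radius }r)=O(r^d)\qquad(r\ge1).
\end{equation}
This shows that $m_\sigma<\infty$. For suppose that a finite set $T\subseteq\ell_\sigma$ has $\rho(T\mid\{u\prec0\})\ge m$. Place a translate of $T$ in each coset of $\ell_\sigma$ that meets $\frac r2\B$, and add these sets in increasing $\prec$-order. For large $r$ this gives $\rho(V\cap r\B)\ge c'mr^d$, with $c'>0$ independent of $m$.

\begin{lem}\label{lem:iso}
The form $\omega$ vanishes on $\ell_\sigma$. In particular $d\ge1$.
\end{lem}

\begin{proof}
The group $L=v^{-1}(\ell_\sigma)$ acts on $Y=M(\ell_\sigma)/(M(\ell_\sigma)\cap M(\{u\prec0\}))$, and $\rho(Y)=m_\sigma$. Call a finitely generated $\Z H_\chi$-submodule $\Lambda\subseteq Y$ \emph{full} if $\rho(\Lambda H)=m_\sigma$. For full $\Lambda\subseteq\Lambda'$, let $[\Lambda':\Lambda]$ be the length $\lambda$ of the $t$-torsion submodule of $\Lambda'/\Lambda$.

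This index is additive in towers $\Lambda\subseteq\Lambda'\subseteq\Lambda''$. Indeed, the sequence of torsion submodules is left exact, and its cokernel embeds in $\Gamma t^{-j}/\Gamma$ for some $j$, where $\Gamma$ is a lattice in $\Lambda'H/\Lambda H$. The latter module has rank $0$, so the cokernel has length $0$.

The index therefore extends to an additive function of arbitrary pairs of full submodules, and $x\mapsto[\Lambda:\Lambda x]$ is a homomorphism $L\to\Z$. On $H$ it equals $m_\sigma\chi$. So $\chi([L,L])=0$.
\end{proof}

\subsection{Two counts}

Put $r_n=\rho(V\cap n\B)/n^d$. Let $w_\sigma$ be $m_\sigma$ divided by the covolume of $\pi_\sigma V$ in $U_\sigma$.

Let $\Phi\colon\B\to V_\R$ be a smooth map whose derivative has positive definite symmetric part. Then $\ip{\Phi x-\Phi x'}{x-x'}\ge c'|x-x'|^2$ for some $c'>0$. So $\Phi$ is an embedding, and $\pi_\sigma\Phi^{-1}$ is injective on $\sigma\cap\Phi(\B)$, with positive Jacobian. Define
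\begin{equation}\label{eq:I}
I(\Phi)=\sum_\sigma w_\sigma\vol\bigl(\pi_\sigma\Phi^{-1}(\sigma)\bigr)
=\sum_\sigma w_\sigma\int_{\sigma\cap\Phi(\B)}\det\bigl(\pi_\sigma\,d\Phi^{-1}|_{U_\sigma}\bigr).
\end{equation}
Let $I_\delta(\Phi)$ be the contribution of the sets $\Phi^{-1}(\sigma)\cap\{|x|<\delta\}$. Multiplying $\Phi$ by a positive constant changes neither number.

A smooth function $\varphi$ on $\B$ is \emph{$\kappa$-admissible}, where $\kappa\ge1$, if its Hessian is positive definite and $\nabla\varphi(x)=\kappa x$ for $|x|=1$. Given $\varphi$ and $n$, put $g(x)=n^2\varphi(x/n)$.

\begin{lem}\label{lem:lower}
If $\varphi$ is $\kappa$-admissible, then $\liminf r_n\ge I(\nabla\varphi)$.
\end{lem}

\begin{proof}
For each facet choose a compact set $\sigma^\circ\subseteq\sigma$ in the interior of $\kappa\B$, with boundary of measure zero in $U_\sigma$. Choose also a finite set $T_\sigma\subseteq\ell_\sigma$ with $\rho(T_\sigma\mid\{u\prec0\})=m_\sigma$ for the compatible orders.

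Consider the pairs $(\sigma,p)$ with $p\in n\B$, $\nabla g(p)\in n\sigma^\circ$ and $\pi_\sigma p\in\pi_\sigma V$. For each pair choose $x\in V$ with $\pi_\sigma x=\pi_\sigma p$ and $|x-p|=O(1)$. Then $x+T_\sigma\subseteq n\B$ for large $n$. List the pairs by increasing $g(p)$.

If $(\sigma',p')$ precedes $(\sigma,p)$, convexity gives $\ip{\nabla g(p)}{p'-p}\le-c'|p'-p|^2$. We deduce that $\ip{\nabla g(p)}{y-x}<0$ for all $y\in x'+T_{\sigma'}$. If $\sigma'=\sigma$, the two inner products are equal, because $\nabla g(p)\perp\ell_\sigma$. If $\sigma'\ne\sigma$, they differ by $O(n)$, while $|p'-p|$ is at least a positive multiple of $n$.

Refine $\nabla g(p)$ to an order of $V/\ell_\sigma$. We see that $x+T_\sigma$ adds at least $m_\sigma$ to the rank of the preceding sets. Now count the pairs, and let the sets $\sigma^\circ$ exhaust $\sigma\cap\kappa\B$.
\end{proof}

For the upper bound we use a lattice adapted to $z$. Put $e(q)=z(q)-g(v(q))$. For $T\subseteq V\cap n\B$ put
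\[
\Lambda_T=\A\{q:v(q)\in T,\ e(q)\ge0\},\qquad\Lambda=\Lambda_{V\cap n\B}.
\]
Let $\lambda_T$ be the length of the image of $\Lambda_T$ in $\Lambda/\Lambda t$. It is subadditive in $T$ and at most $\rho(T)$. For $T=V\cap n\B$ it equals $n^dr_n$.

\begin{lem}\label{lem:upper}
There is a constant $c_*$ with the following property. If $\varphi$ is $\kappa$-admissible, $\Phi=\nabla\varphi-J$ and $0\le\delta<1$, then
\[
\limsup_{n\to\infty}\ n^{-d}\lambda_{\{x\in V:\ \delta n\le|x|\le n\}}\le I(\Phi)-I_\delta(\Phi)+c_*/\kappa.
\]
\end{lem}

\begin{proof}
Constants may depend on $\varphi$ unless we say otherwise, but never on $n$. Put $\psi_x=n\Phi(x/n)$. The map $x\mapsto\psi_x$ is uniformly bi-Lipschitz. If $x=v(q)$ and $v(pq)$ lie in $n\B$, then \eqref{eq:z} gives
\begin{equation}\label{eq:e}
e(pq)=e(q)+z(p)-\ip{\psi_x}{v(p)}+O(|v(p)|^2).
\end{equation}

\emph{A local estimate.} Given finite sets $T,T'\subseteq V$ with $0\in T$, and a constant $c_1$, there is $c_2$ such that
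\begin{equation}\label{eq:local}
\lambda_{x+T}\le\rho(T\mid T')
\end{equation}
whenever $x+(T\cup T')\subseteq n\B$, $|\psi_x|\le c_1$ on $T$, and $\psi_x\le-c_2$ on $T'$.

To see this, choose $q$ over $x$ with $0\le e(q)<1$. By \eqref{eq:e}, $\Lambda_{x+T}q^{-1}$ is one of finitely many lattices in $M(T)$. Its intersection with $M(T')$ is finitely generated over $\Z H_\chi$, and so lies in $\A\{p:v(p)\in T',\,z(p)\ge-c'\}$ for a fixed $c'$. For large $c_2$, formula \eqref{eq:e} now gives $\Lambda_{x+T}\cap M(x+T')\subseteq\Lambda t$. Thus the image of $\Lambda_{x+T}$ in $\Lambda/\Lambda t$ is a quotient of $\Gamma/\Gamma t$, where $\Gamma$ is a lattice in a module of rank $\rho(T\mid T')$. This proves \eqref{eq:local}.

\emph{Choice of constants.} By \eqref{eq:gain} and \eqref{eq:local} there is $c_0$ such that $\lambda_{\{x\}}=0$ if $\dist(\psi_x,C)\ge c_0$ and $x+(D\cup\{0\})\subseteq n\B$.

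Suppose that $\psi_x$ and $\psi_{x'}$ are within $c_0$ of $U_\sigma$, and that $x'-x\in\ell_\sigma$. Then
\[
c'|x'-x|^2\le\ip{\psi_{x'}-\psi_x}{x'-x}\le2c_0|x'-x|.
\]
So $x'-x$ lies in a fixed finite set $T_\sigma\subseteq\ell_\sigma$. By the noetherian property and compactness, there is a finite set $D_\sigma\subseteq V\setminus\ell_\sigma$ such that $\rho(T_\sigma\mid\{u\in D_\sigma:u\prec0\})\le m_\sigma$ for all compatible orders.

Call $x$ \emph{interior} if $|x|\le n-c_3$. We take $c_3$ so large that, for interior $x$, the translates by $x$ of $D$, $T_\sigma$ and $D_\sigma$ lie in $n\B$, and the $c_0$-ball about $\psi_x$ lies in $n\Phi(\B)$.

\emph{Points that are not interior.} Here $\psi_x=\kappa x-Jx+O(1)$. Suppose that $\dist(x,C)\ge c_4n/\kappa$, and let $T'$ be given by \eqref{eq:gain} for $\psi=x$. For large $n$ we have $x+T'\subseteq n\B$. We also have $\psi_x\le-n$ on $T'$, provided $c_4$ is large in terms of $c$, $D$ and $J$ alone. Then $\lambda_{\{x\}}=0$.

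The other non-interior points are covered by $O(\kappa^{d-1})$ balls of radius $O(n/\kappa)$, with constants independent of $\varphi$ and $\kappa$. By \eqref{eq:crude} they contribute at most $c_*n^d/\kappa$.

\emph{Interior points.} Only those with $\dist(\psi_x,C)<c_0$ contribute. Let $Z$ be the union of the cells of $C$ of dimension less than $d$ and the sets $\sigma\cap u^\perp$, $u\in D_\sigma$. Fix $\eta>0$. The contributing points with $\dist(\psi_x,Z)\le\eta n$ number $O(\eta n^d)+o(n^d)$, and each contributes at most $\rho(\{0\})$.

For each remaining point, $\psi_x$ is within $c_0$ of a point of some facet $\sigma$, and $|\psi_x|$ is at least a positive multiple of $\eta n$ on $D_\sigma$. So \eqref{eq:local} gives $\lambda_{x+T_\sigma}\le m_\sigma$. Thus the remaining points that belong to $\sigma$ and lie in one coset of $\ell_\sigma$ contribute at most $m_\sigma$ altogether. If $|x|\ge\delta n$, then $\pi_\sigma x/n$ is within $o(1)$ of the compact set $\pi_\sigma(\Phi^{-1}(\bar\sigma)\cap\{|y|\ge\delta\})$. Counting cosets bounds the total by $n^d(I(\Phi)-I_\delta(\Phi)+o(1))$. Finally let $\eta\to0$.
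\end{proof}

\subsection{Balancing}

\begin{prp}\label{prp:bal}
\begin{enumerate}[(i)]
\item The limit $\mu=\lim r_n$ exists and equals $I(\mathrm{id})$.
\item Let $W$ be a wall. For a facet $\sigma$ adjacent to $W$, let $\nu_\sigma\in U_\sigma$ be the inward unit normal along $W$. Then
\begin{equation}\label{eq:bal}
\sum\nolimits_\sigma w_\sigma\nu_\sigma=0.
\end{equation}
\item If $\varphi$ is $\kappa$-admissible, then $I(\nabla\varphi-J)=I(\mathrm{id}-J/\kappa)$. This number tends to $\mu$ as $\kappa\to\infty$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\varphi$ be $1$-admissible. Apply Lemma \ref{lem:upper} to $\kappa\varphi$, with $\delta=0$, and let $\kappa\to\infty$. Since $I(\kappa\nabla\varphi-J)=I(\nabla\varphi-J/\kappa)$ tends to $I(\nabla\varphi)$, we get $\limsup r_n\le I(\nabla\varphi)$. With Lemma \ref{lem:lower}, this shows that $\lim r_n=I(\nabla\varphi)$ for \emph{every} $1$-admissible $\varphi$. In particular (i) holds.

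Let $f$ be smooth with compact support in the open unit ball. For small $s$, the inverse of $\mathrm{id}+s\nabla f$ is the gradient of a $1$-admissible function, namely the Legendre transform of $\frac12|x|^2+sf$. Differentiating \eqref{eq:I} at $s=0$ gives $\sum w_\sigma\int_\sigma\Delta_\sigma f=0$, where $\Delta_\sigma$ is the Laplacian of $U_\sigma$. Take $f=\beta\cdot\ip y\cdot$, where $y\perp W$ and $\beta\ge0$ is a bump function near a point of $W$. The divergence theorem gives $\ip y{\sum w_\sigma\nu_\sigma}=0$. This proves (ii).

For (iii), orient the facets. Let $\eta_\sigma$ be the pull-back under $\pi_\sigma$ of the volume form of $U_\sigma$. This constant $d$-form has the primitive $\theta_\sigma=\frac1d\iota_x\eta_\sigma$, which depends linearly on $\eta_\sigma$. We have
\[
I(\Phi)=\sum\nolimits_\sigma w_\sigma\int_{\sigma\cap\Phi(\B)}(\Phi^{-1})^*d\theta_\sigma .
\]
Apply Stokes' theorem. Near a wall $W$, orient all adjacent facets so that $\eta_\sigma=\nu_\sigma\wedge\eta_W$, for a fixed volume form $\eta_W$ of $W$. They then induce the same orientation on $W$, and $\sum w_\sigma\theta_\sigma=0$ by \eqref{eq:bal}. So the wall terms cancel. The remaining terms depend only on the restriction of $\Phi$ to the unit sphere, where $\nabla\varphi-J$ agrees with $\kappa\,\mathrm{id}-J$.
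\end{proof}

\subsection{Two consequences}\label{ss:cons}

\begin{thm}\label{thm:escape}
For every $\varepsilon>0$ and all sufficiently large $n$,
\[
\A\not\subseteq\A\{q\in Q:|v(q)|\le n,\ z(q)\ge\varepsilon n^2\}.
\]
\end{thm}

\begin{proof}
Fix $0<\delta\le\frac14$ with $\delta(1+\|J\|)<\varepsilon/4$. For each large $\kappa$ there is a radial $\kappa$-admissible function $\varphi$ that equals $\delta|x|^2$ on $\frac12\B$. Put $\Phi=\nabla\varphi-J$. The number $I_\delta(\Phi)$ is positive and independent of $\kappa$. By Proposition \ref{prp:bal} we can choose $\kappa$ so that
\[
I(\Phi)-I_\delta(\Phi)+c_*/\kappa<\mu.
\]
By Lemma \ref{lem:upper}, for all large $n$ the points with $|x|\ge\delta n$ do not account for the whole of $\Lambda/\Lambda t$. So there is $q_0$ with $|v(q_0)|<\delta n$, $e(q_0)\ge0$ and $\A q_0\not\subseteq\Lambda t$. Note that $z(q_0)\ge0$.

Suppose that $|v(p)|\le n/4$ and $z(p)\ge\varepsilon(n/4)^2$. Then $|v(pq_0)|\le n/2$ and, for large $n$,
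\[
e(pq_0)\ge\varepsilon n^2/16-\|J\|\delta n^2/4-\delta n^2/4\ge1.
\]
Hence $\A pq_0\subseteq\Lambda t$. The sets $\A p$ therefore cannot span a subgroup containing $\A$. Replace $n$ by $4n$.
\end{proof}

\begin{prp}\label{prp:extend}
Let $A$ be weakly tame. Let $B\ne0$ be a subgroup of $V$ on which $\omega$ vanishes, with $B\cap\rad\omega=0$. Then every character of $H_B=v^{-1}(B)$ that extends $\chi$ lies in $\Delta(H_B)$.
\end{prp}

\begin{proof}
By \eqref{eq:crit} and weak tameness, $C\cap-C=\{0\}$. Let $\pi$ denote restriction of linear forms to $B$. Choose a facet $\sigma_0$ for which $\dim\pi U_{\sigma_0}$ is maximal, and put $U=U_{\sigma_0}$. We claim that $\ell_{\sigma_0}\cap B=0$.

Suppose instead that $0\ne u\in\ell_{\sigma_0}\cap B$. Then $Ju\ne0$ and $\pi(Ju)=0$. By Lemma \ref{lem:iso}, $Ju\in U_\sigma$ whenever $u\in\ell_\sigma$. Choose $x\in\sigma_0$ outside the following subspaces, each of which meets $U$ in a proper subspace:
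\begin{itemize}
\item the spans of the walls;
\item $\spn(\tau)+\R Ju$, for the cells $\tau$ of dimension at most $d-2$;
\item $\pi^{-1}(\pi U_\sigma)$, for the facets with $\pi U_\sigma\not\supseteq\pi U$.
\end{itemize}
If the closure of a facet $\sigma$ meets the line $x+\R Ju$, then $\pi U_\sigma=\pi U$ by maximality. So $u\in\ell_\sigma$ and $Ju\in U_\sigma$. The line can leave a facet only by crossing a wall $W$ transversally, and all facets adjacent to $W$ then have span $\spn(W)+\R Ju=U$. By \eqref{eq:bal} there is one on each side of $W$. So the whole line lies in $C$. As $C$ is a closed cone, $\pm Ju\in C$. This contradiction proves the claim.

A generic $\psi\in\sigma_0$ is therefore injective on $B$. Adding points in increasing order of $\psi$ shows that $\rho(T)\ge|T|$ for all finite $T\subseteq B$.

Now suppose that an extension $\chi'$ of $\chi$ is not in $\Delta(H_B)$. Then $\A\subseteq\A E$ for a finite set $E\subseteq\{\chi'\ge1\}$. Let $T=B\cap r\B$, and consider the lattice $\Gamma=\A\{h:v(h)\in T,\ \chi'(h)\ge0\}$ in $M(T)$. Its part over $x$ lies in $\Gamma t$ whenever $x+v(E)\subseteq T$. Hence $\rho(T)=o(|T|)$ as $r\to\infty$, a contradiction.
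\end{proof}

\subsection{From discrete to real characters}

\begin{prp}\label{prp:real}
If $A$ is Heisenberg-tame, then no maximal character $\chi\colon H\to\R$, discrete or not, satisfies $\pm\chi\in\Delta(H)$.
\end{prp}

\begin{proof}
Suppose that $\pm\chi\in\Delta(H)$. The group $V=Q/H$ is free abelian, by maximality. Let $T$ be the space of characters of $H$ that vanish on $\ker\chi$. Each $\tau\in T$ is invariant and defines a form $\omega_\tau$ on $V$. By Corollary \ref{crl:rational} there is an open set $O=-O\subseteq T\setminus\{0\}$ with $\chi\in O\subseteq\Delta(H)$.

Let $B\le V$ be an isolated subgroup on which all the forms $\omega_\tau$ vanish, and let $H_B$ be its preimage in $Q$. We claim that every character $\chi'$ of $H_B$ with $\chi'|_H\in O$ lies in $\Delta(H_B)$. We use induction on the rank of $B$, the case $B=0$ being clear.

Let $B\neq0$. By maximality of $\chi$, the $\tau$ with $B\subseteq\rad\omega_\tau$ form a proper subspace of $T$. Since $\Delta(H_B)$ is closed, we may assume that $\chi'$ is discrete and that, for $\tau=\chi'|_H$, the subgroup $B'=B\cap\rad\omega_\tau$ is smaller than $B$. The restriction of $\chi'$ to $H_{B'}$ is invariant, and it lies in $\Delta(H_{B'})$ by induction. After rescaling it, apply Proposition \ref{prp:extend} to $B/B'$. This proves the claim.

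Choose a rational $\tau_0\in O$ for which $\omega_{\tau_0}$ has the largest rank occurring in $T$, and let $B=V\cap\rad\omega_{\tau_0}$. Every $\omega_\tau$ vanishes on $B$. For the Schur complement of the non-degenerate block of $\omega_{\tau_0}+s\omega_\tau$ is $s\,\omega_\tau|_B+O(s^2)$, and it is zero for small $s$. Extend $\tau_0$ to a rational character $\chi'$ of $H_B$. It is discrete and maximal, and $\pm\chi'\in\Delta(H_B)$ by the claim. This contradicts tameness.
\end{proof}

\section{The necessity of tameness}\label{sec:nec}

\begin{thm}\label{thm:nec}
Let $Q$ be any polycyclic group. If some extension $G$ of $A$ by $Q$ is of type $\FP_2$, or if $A$ satisfies condition (iii) of Theorem \ref{thm:B}, then $A$ is Heisenberg-tame.
\end{thm}

\subsection{Partitions of $Q$}

Let $X$ be a finite symmetric generating set of $G$. Let $Y$ be the Cayley graph, with edges from $g$ to $xg$, on which $G$ acts from the right. The quotient $Y/A$ has vertex set $Q$. Lifting closed paths gives a $Q$-homomorphism $\hol\colon H_1(Y/A)\to A$. For $S\subseteq Q$, let $A[S]$ be the image of the cycles in the full subgraph on $S$.

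\begin{lem}\label{lem:tree}
If $G$ is of type $\FP_2$, there is a finite set $E\subseteq Q$ such that, for every partition $Q=S\sqcup S'$, we have $A[ES]=A$ or $A[ES']=A$.
\end{lem}

\begin{proof}
Choose $l\geq1$ so that $H_1(Y)$ is generated by loops of length at most $l$, and $A$ is generated by the images of the loops of length at most $l$ in $Y/A$. Let $E$ be the ball of radius $l$ in $Q$. Let $Y_+$ and $Y_-$ be the preimages in $Y$ of the full subgraphs on $ES$ and $ES'$. Every edge, and every loop of length at most $l$, lies in one of them.

Form the graph whose vertices are the components of $Y_+$ and of $Y_-$, and whose edges are the components of $Y_+\cap Y_-$. By the Mayer--Vietoris sequence it is a tree. The group $A$ acts on it and is generated by elements that fix vertices. The stabilizers of the two kinds of vertices lie in $A[ES]$ and $A[ES']$ respectively.

If $A[ES']\ne A$, one of these generators fixes no vertex of the second kind. It then fixes exactly one vertex, which is of the first kind. As $A$ is abelian, all of $A$ fixes that vertex. So $A[ES]=A$.
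\end{proof}

If $G=Q\ltimes A$ and $X\subseteq\A^{\pm1}\cup Q$, then $A[S]\subseteq\A S$, and the lemma gives condition (iii) of Theorem \ref{thm:B}. For non-split extensions we use a substitute.

\begin{lem}\label{lem:part}
Assume either hypothesis of Theorem \ref{thm:nec}. Let $K\lhd Q$ and let $t\in Q$ be central modulo $K$. Then $\A$ can be chosen so that, for every partition $Q=S\sqcup S'$ into unions of cosets of $K$,
\[
A(1-t)\subseteq\A S\quad\text{or}\quad A(1-t)\subseteq\A S'.
\]
\end{lem}

\begin{proof}
This is trivial under condition (iii). In the other case, let the image $\bar X$ of $X$ in $Q$ contain $1$, $t$ and generators of $K$. Join each vertex $y$ to $yt$ by a path in $Ky\cup tKy$. For a cycle $c$, these paths express $c-ct$ as a sum of cycles, each lying in $K\bar X^2y$ for some vertex $y$ of $c$.

The $1$-chains on $K\bar X^2$ form a finitely generated $\Z K$-module. So $A[K\bar X^2]\subseteq\mathcal BK$ for some finite $\mathcal B\subseteq A$. Hence $A[ES](1-t)\subseteq\mathcal BES$ whenever $S=SK$. Let $\A$ contain all $bu$ with $b\in\mathcal B$ and $u\in E$, and apply Lemma \ref{lem:tree}.
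\end{proof}

\subsection{Proof of Theorem \ref{thm:nec}}

Let $\chi\colon H\to\Z$ be a surjective maximal character. Put $K=\ker\chi$, choose $t$ with $\chi(t)=1$, and take $\A$ as in Lemma \ref{lem:part}. The following observation removes the factor $1-t$. Let $B\subseteq A$ be a subgroup that is stable under $H_\chi$ or under $H_{-\chi}$, and let $\chi(t')=1$. Then
\begin{equation}\label{eq:cancel}
a\in BH\ \text{ and }\ a(1-t')\in B\quad\Longrightarrow\quad a\in B.
\end{equation}
Indeed, with the appropriate sign, both $a-at'^{\pm j}$ and $at'^{\pm j}$ lie in $B$ for large $j$.

If $H=Q$, apply Lemma \ref{lem:part} to $S=Q_\chi$. By \eqref{eq:cancel}, $A=\A Q_\chi$ or $A=\A Q_{-\chi}$. This holds for every discrete character of $Q$, so $A$ is weakly tame.

Now let $H\ne Q$, and suppose that $\pm\chi\in\Delta(H)$. We use the notation of Section \ref{sec:fan}. By maximality, $J$ is invertible. For a small $\varepsilon>0$ and a large $n$, put
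\[
B_\pm=\A\{q:|v(q)|\le n,\ \pm z(q)\ge\varepsilon n^2\},\qquad
h_\pm(q)=\inf\{j\in\Z:\A qt^{\pm j}\subseteq B_\pm\}.
\]
For $|v(q)|\le n$ we have $h_\pm(q)\le\varepsilon n^2\mp z(q)+1$; the value $-\infty$ is allowed. The sum
\[
\Theta(x)=h_+(q)+h_-(q),\qquad x=v(q),
\]
depends only on $x$. Theorem \ref{thm:escape}, applied to $\chi$ and to $-\chi$, gives $\Theta(0)\ge2$.

\emph{$\Theta$ is negative for $n/4\le|x|\le n/2$.} By weak tameness, \eqref{eq:crit} and compactness, there is a finite set $E_0\subseteq Q$ with the following property. For each unit vector $\psi\in V_\R$ there is $E_\psi\subseteq E_0$ such that $\A\subseteq\A E_\psi$, and either $\psi\ge1$ on $v(E_\psi)$ or $\psi\le-1$ on $v(E_\psi)$.

Take $\psi=Jx/|Jx|$ and $k=\lfloor\beta n\rfloor$. Then $\A q\subseteq\A E_\psi^kq$. For $p\in E_\psi^k$ we have $|v(p)|=O(k)$ and $z(p)=O(k^2)$. So \eqref{eq:z} gives, with one sign for all $p$,
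\[
\pm\bigl(z(pq)-z(q)\bigr)\ge k|Jx|-O(k^2).
\]
Fix $\beta$ small, independently of $\varepsilon$ and $n$. Then $|v(pq)|\le n$, and the right side is at least $c'n^2$ with $c'>0$. This improves the bound on one of $h_\pm(q)$ by $c'n^2$. Hence $\Theta(x)\le(2\varepsilon-c')n^2+2$, which is negative if we take $\varepsilon<c'/2$ and $n$ large.

\emph{$\Theta$ has no interior maximum.} By Lemma \ref{lem:part} and the compactness of the space of partitions, there is a finite set $E_1\subseteq Q$, independent of $n$, such that for each partition as in that lemma the finite set $(\A\cup\A t^{-1})(1-t)$ lies in $\A(S\cap KE_1)$ or in $\A(S'\cap KE_1)$.

Let $m\ge2$ be the maximum of $\Theta$ on $V\cap\frac n2\B$. It is attained at a point $x$ with $|x|<n/4$. Choose $q$ over $x$ with $h_+(q)=0$, so that $h_-(q)=m$. Put $t'=q^{-1}tq$ and $S=\{p:h_+(pq)\le0\}$. For $p\in S'\cap KE_1$ we have $h_+(pq)\ge1$ and $\Theta(v(pq))\le m$, so $h_-(pq)\le m-1$. Consequently
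\[
\A t^{-1}q(1-t')\subseteq B_+\qquad\text{or}\qquad\A q(1-t')\subseteq B_-t^{m-1}.
\]
By \eqref{eq:cancel}, $h_+(q)\le-1$ or $h_-(q)\le m-1$. Both are false. \qed

\section{Construction of a finite presentation}\label{sec:suff}

\begin{thm}\label{thm:suff}
If $\gamma_3Q$ acts nilpotently on $A$ and $A$ is Heisenberg-tame, then every extension $G$ of $A$ by $Q$ is finitely presented.
\end{thm}

We truncate a presentation of $G$ and show that the resulting group is still abelian-by-polycyclic. The proof is an induction along the values of a function $F$.

\subsection{Step 1: reduction}

Let $\Gamma/\gamma_3Q$ be the torsion subgroup of $Q/\gamma_3Q$, and put $\bar Q=Q/\Gamma$. The hypothesis on $\gamma_3Q$ makes $A_0=\A\Gamma$ a finitely generated abelian group. Enlarge $\A$ so that it generates $A_0$ additively. Let $Z$ be the isolator of $\bar Q'$ in $\bar Q$. Choose a finite symmetric generating set $X$ of $G$ that contains $\A$ and lifts of generators of $\Gamma$ and of $Z$.

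Let $G_L$ be the group with generators $X$ whose relators are the relators of $G$ of length at most $L$. Any given relation of $G$ holds in $G_L$ for large $L$. In particular, for large $L$, the subgroup $\hat A_0=\langle\A\rangle$ of $G_L$ maps isomorphically onto $A_0$, and its normal closure is $\ker(G_L\to Q)$. We shall prove:
\begin{equation}\label{eq:goal}
\text{for all large }L,\text{ the group }\ker(G_L\to\bar Q)\text{ normalizes }\hat A_0.
\end{equation}
Given this, $\ker(G_L\to Q)$ centralizes $\hat A_0$, because $\hat A_0$ embeds in $G$ and $A$ is abelian. So this kernel is abelian. By Hall's theorem $G_L$ satisfies the maximal condition on normal subgroups, and its quotient $G$ is finitely presented.

\subsection{Step 2: the function $F$}

In exponential coordinates, $\bar Q$ is a discrete subgroup of $V_\R\oplus Z_\R$ with product
\[
(v,z)(v',z')=(v+v',\,z+z'+\tfrac12[v,v']).
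\]
Here $V=\bar Q/Z$, and $Z_\R$ is spanned by $[V_\R,V_\R]$. Write $q=(v_q,z_q)$, and fix inner products on both summands. Define a skew operator $\Omega_z$ and a positive semidefinite operator $S_z$ by
\[
\ip{\Omega_zv}a=\ip z{[a,v]},\qquad S_z=\bigl(|z|^2\,\Omega_z^{T}\Omega_z\bigr)^{1/4}.
\]
Then $\ker S_z=\ker\Omega_z$, and $S_z$ is positively homogeneous of degree one in $z$.

Since $A$ is weakly tame, there is $0<\eta<1$ such that, for every unit vector $\psi\in V_\R$, the $\eta$-ball about $\psi$ or the one about $-\psi$ misses $\Delta(Q)$. Fix $b>0$ with $\|\Omega_z\|^{1/2}<2b\eta$ for $|z|=1$. Put
\[
F(v,z)=|z|^2+b\ip{S_zv}v+|v|^{12}.
\]

\begin{lem}\label{lem:limit}
Every sequence $q\to\infty$ in $\bar Q$ has a subsequence along which, for suitable numbers $N>0$ and all $w,u\in\bar Q$, the quotient $(F(wqu)-F(q))/N$ converges to
\[
f(w,u)=2\ip\zeta{z_{wu}}+\ip{\psi+\beta}{v_w}+\ip{\psi-\beta}{v_u}+b\ip{S_\zeta v_{wu}}{v_{wu}}.
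\]
Here $|\zeta|+|\psi|=1$ and $|\beta|<\eta$. If $\zeta\ne0$, then $\beta\perp\ker\Omega_\zeta$.
\end{lem}

\begin{proof}
For $q=(v,z)$ put $p=2bS_zv+12|v|^{10}v$ and $N=|z|+|p|$. The two summands of $p$ have non-negative inner product. Hence $|p|\ge2b|S_zv|$ and $|p|\ge12|v|^{11}$. In particular $N\to\infty$ and $1+|v|=O(N^{1/11})$.

We have $wqu=(v+v_{wu},z')$, where $z'=z+z_{wu}+\frac12[v_w-v_u,v]$. For positive semidefinite matrices, $\|P^{1/4}-P'^{1/4}\|\le\|P-P'\|^{1/4}$ \cite[Thm.\ X.1.1]{Bha}. Since $S_z^4$ is a homogeneous quartic polynomial in $z$, this gives
\[
\|S_{z'}-S_z\|\,(1+|v|)^2=O\bigl(N^{(3+1/11)/4+2/11}\bigr)=o(N).
\]
Expanding the three terms of $F$, we find that $F(wqu)-F(q)$ equals
\[
2\ip z{z_{wu}}+\ip{\Omega_zv}{v_w-v_u}+\ip p{v_{wu}}+b\ip{S_zv_{wu}}{v_{wu}}+o(N).
\]

For $z\neq0$ write $\Omega_z=R_zS_z$, with $R_z=0$ on $\ker S_z$. Then $R_zR_z^T=(\Omega_{z/|z|}^T\Omega_{z/|z|})^{1/2}$. So $|\Omega_zv|\le\|R_z\|\,|p|/2b$, and $\sup\|R_z\|<2b\eta$. Pass to a subsequence on which $z/N\to\zeta$, $p/N\to\psi$ and $\Omega_zv/N\to\beta$. Then $|\beta|<\eta$. If $\zeta\ne0$ and $a\in\ker\Omega_\zeta$, then $R_z^Ta\to0$, and so $\ip\beta a=\lim\ip{S_zv/N}{R_z^Ta}=0$.
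\end{proof}

\subsection{Step 3: properties of the limit}

Fix such a limit $f$. If $\zeta\ne0$, choose $y\in X$ whose image lies in $Z$ and has $\ip\zeta{z_y}<0$. If $\zeta=0$, then $\psi+\beta\ne0$, and we choose $y\in X$ with $\ip{\psi+\beta}{v_y}<0$. In both cases there is $c>0$ with
\begin{equation}\label{eq:desc}
f(yw,u)=f(wy,u)=f(w,u)-c\qquad\text{for all }w,u.
\end{equation}
We work in the Cayley graph of $\bar Q$ with edges from $q$ to $xq$, $x\in X$, loops included. There are three consequences.

\smallskip
(a) \emph{Each $w$ with $f(w,1)\le0$ is joined to $y$ by a path on which $f(\cdot,1)<0$, except possibly at $w$.} Go from $w$ to $y^jw$ for a large $j$. If $\zeta\ne0$ this is $wy^j$. If $\zeta=0$, move to $wy^j$ by generators of $Z$, which leave $f$ unchanged. Then follow a word for $w$ backwards to $y^j$, and return to $y$. By \eqref{eq:desc} the path has the required property.

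\smallskip
(b) \emph{For each finite $U\subseteq\bar Q$ and all $q$ outside a finite set, some $x\in X$ satisfies $F(xqu)<F(qu)$ for all $u\in U$.} Otherwise a sequence of exceptions would have a limit violating \eqref{eq:desc}. If $1\in U$, repeated use of (b) leads from any vertex into a fixed finite set, from which we continue to $1$ along fixed paths. We call the result a \emph{$U$-descent}.

\smallskip
(c) \emph{One of the following holds.}
\begin{itemize}
\item[(L)] $A=\A\{w\in Q:f(w,1)<0\}$.
\item[(R)] For each finite $W\subseteq\bar Q$ there is a finite $U\subseteq Q$ with $\A\subseteq\A U$ and $f(w,u^{-1})<0$ for all $w\in W$, $u\in U$.
\end{itemize}
If $\zeta=0$, then $f(w,u)=\ip{\psi+\beta}{v_w}+\ip{\psi-\beta}{v_u}$. By the choice of $\eta$, either $-(\psi+\beta)$ or $\psi-\beta$ lies outside $\Delta(Q)$. By \eqref{eq:crit}, the first case gives (L) and the second gives (R).

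If $\zeta\ne0$, let $H=\{h\in Q:\Omega_\zeta v_h=0\}$ and $\chi(h)=2\ip\zeta{z_h}+\ip\psi{v_h}$. This is a maximal character. Both $S_\zeta$ and $\beta$ annihilate $v_h$ for $h\in H$, so
\[
f(hw,1)=f(w,h)=f(w,1)+\chi(h).
\]
By Proposition \ref{prp:real}, either $-\chi$ or $\chi$ lies outside $\Delta(H)$. Again \eqref{eq:crit} gives (L) or (R).

\subsection{Step 4: proof of \eqref{eq:goal}}

Enumerate $\bar Q$ by increasing $F$, breaking ties arbitrarily; the first vertex is $1$. A word $x_k\cdots x_1$ traces the path $1,x_1,x_2x_1,\dots$, and the elements of $\ker(G_L\to\bar Q)$ are represented by the loops at $1$.

Suppose that \eqref{eq:goal} fails for arbitrarily large $L$. Let $q=q_L$ be the first vertex such that some loop at $1$ through vertices $\le q$ does not normalize $\hat A_0$ in $G_L$. The loops in a finite graph form a finitely generated group, and each fixed loop normalizes $\hat A_0$ for large $L$. So $q_L\to\infty$. Pass to a subsequence that has a limit $f$ and on which $\{x\in X:xq<q\}$ is constant. From now on $L$ is a large member of this subsequence.

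By (b), the subgraph on the vertices $<q$ is connected, and it contains $yq$. Let $s$ be any word tracing a path from $1$ to $yq$ in this subgraph and then the edge from $yq$ to $q$. The loops at $1$ through vertices $\le q$ are generated by the loops through vertices $<q$ and by the elements $r^s=s^{-1}rs$, where $r$ runs through a finite set $\mathcal R$ of words that does not depend on $L$. Namely, $\mathcal R$ consists of the generators with trivial image in $\bar Q$, and of one word for each $x$ with $xq<q$. That word steps to $x$, follows the path (a) to $y$, and steps back to $1$. We show that, for a suitable $s$, every $r^s$ normalizes $\hat A_0$. This will contradict the choice of $q$.

\emph{Case} (L). In $G$ we can write
\[
r=\gamma^y\,a_1^{w_1}\cdots a_k^{w_k}.
\]
Here $\gamma$ is a word in the lifted generators of $\Gamma$, each $a_i$ lies in $A_0$, and $f(w_i,1)<0$. By (a), and since $A_0$ is $\Gamma$-invariant, we may take $w_i$ to be a word whose path first steps to $y$ and then stays in $\{f(\cdot,1)<0\}$. For large $L$ this equation holds in $G_L$. After conjugation by $s$ and free reduction, each factor is a loop through vertices $<q$. So $r^s$ normalizes $\hat A_0$.

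\emph{Case} (R). Let $W$ be the set of vertices on the loops in $\mathcal R$, take $U$ as in (R), and represent the elements of $U$ by fixed words. Let $s$ be the reverse of a $(U^{-1}\cup\{1\})$-descent from $q$. By \eqref{eq:desc} we may take its first step to be $y$.

For $u\in U$, consider the loop $u\,r^su^{-1}$. Its vertices lie in a fixed finite set, or have the form $pu^{-1}$ with $p$ on the descending part of $s$, or have the form $wqu^{-1}$ with $w\in W$. We have
\[
F(pu^{-1})\le F(qu^{-1})<F(q)\qquad\text{and}\qquad F(wqu^{-1})<F(q).
\]
So this loop normalizes $\hat A_0$, which means that $r^s$ normalizes $\hat A_0^{\,u}$. Hence $r^s$ normalizes $\hat A_1=\langle\hat A_0^{\,u}:u\in U\rangle$. For large $L$, the group $\hat A_1$ contains $\hat A_0$ and maps isomorphically onto the finitely generated abelian subgroup $A_0U$ of $G$. The image of $r^s$ in $G$ normalizes $A_0$, because it lies over $\Gamma$. Therefore $r^s$ normalizes $\hat A_0$.

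This proves \eqref{eq:goal}, and with it Theorem \ref{thm:suff}. \qed

\section{Conclusion, an example and remarks}\label{sec:end}

\subsection{Proofs of the main results}

Since $G$ is finitely generated and $Q$ is finitely presented, $A$ is a finitely generated module.

\emph{Theorem \ref{thm:B}.} The implication (i)$\Rightarrow$(ii) is standard. Theorem \ref{thm:nec} gives (ii)$\Rightarrow$(iv) and (iii)$\Rightarrow$(iv). Theorem \ref{thm:suff} gives (iv)$\Rightarrow$(i). Under (iv) it also shows that $Q\ltimes A$ is finitely presented, and then (iii) follows from Lemma \ref{lem:tree}.

\emph{Theorem \ref{thm:A}.} If $P$ is as stated, its preimage in $G$ is finitely presented by Theorem \ref{thm:suff}, and hence so is $G$. Conversely, let $G$ be finitely presented. By \eqref{eq:Brookes} there is a normal subgroup $G_1$ of finite index with $\gamma_3G_1$ nilpotent. Let $P$ be its image in $Q$. Since $[A,\gamma_3G_1]\subseteq\gamma_3G_1$, the group $\gamma_3P$ acts nilpotently on $A$. Theorem \ref{thm:nec}, applied to the preimage of $P$, shows that $A$ is Heisenberg-tame over $P$.

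\emph{Corollaries \ref{crl:C} and \ref{crl:D}.} The first follows at once from Theorem \ref{thm:A}. For the second, a maximal character of a Heisenberg group $Q$ has domain $Q$ or $Q'$. So Heisenberg-tameness means that $\Delta(Q)$ and $\Delta(Q')$ contain no pair of opposite non-zero characters. This is Strebel's condition. \qed

\subsection{An example}

Let $Q=\langle x,y\rangle$ be the Heisenberg group of rank one, with $t=[x,y]$, and let
\[
A=\Z Q\big/\bigl((1+x-y)\Z Q+(2t-3)\Z Q\bigr).
\]
The first relation makes $A$ weakly tame, by the calculation in \cite[\S5.1]{Str}. So $Q\ltimes A$ passes the test of Bieri, Neumann and Strebel.

The group $Q$ acts on $\mathbb Q(T)$ by $f\cdot x=Tf(T)$ and $f\cdot y=(1+T)f(3T/2)$. Here $t$ acts as $3/2$, and the function $1$ satisfies both relations. Hence the generator of $A$ spans a copy of $\Z[1/6]$ over $\Z\langle t\rangle$. This module is finitely generated neither over $\Z[t]$ nor over $\Z[t^{-1}]$. By Theorem \ref{thm:nec}, no extension of $A$ by $Q$ is of type $\FP_2$. If $2t-3$ is replaced by $t-2$, then every extension is finitely presented.

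\subsection{Remarks}

a) For a general group of class two, Strebel's requirement on $Q'$ is not necessary, as an example from \cite{RS} shows; see \cite[Rem.\ 3.3]{Str}. Theorem \ref{thm:B} says what replaces it. A discrete character of $Q'$ has to be tested, through its extensions, on the subgroup of those elements whose commutators it annihilates.

b) Theorem \ref{thm:nec} holds for all polycyclic groups $Q$. Brookes' theorem enters only in the proof of Theorem \ref{thm:A}, and we have used it only for finitely presented groups. We therefore do not claim the equivalences of Theorem \ref{thm:B} without the hypothesis on $\gamma_3Q$.

\end{document}
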